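\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ol}{\overline}
\newcommand{\pa}{\partial}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Si}{\Sigma}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[KdV asymptotics for steplike finite-gap initial data]{Long-time asymptotics on the whole line for the KdV equation with steplike finite-gap initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

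\keywords{KdV equation, shock problem, finite-gap background, Whitham modulation, solitons}
\subjclass[2020]{Primary 37K40, 35Q53; Secondary 37K15, 34L25}

\begin{abstract}
We find the long-time asymptotics of KdV solutions whose initial data tend to two arbitrary finite-gap potentials as $x\to\pm\infty$. The solution resolves into the modulated finite-gap wave predicted by Bikbaev and Novokshenov, finitely many solitons, and finitely many trains of asymptotic solitons, all with explicit phases. For generic data the formulas hold uniformly on the whole line, across every transition region. The only spatial weight required is a first moment.
\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the long-time behavior of solutions of the Korteweg--de Vries (KdV) equation
\be\label{kdv}
q_t(x,t)-6q(x,t)q_x(x,t)+q_{xxx}(x,t)=0
\ee
with steplike finite-gap initial data $q_0(x)=q(x,0)$, that is,
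\be\label{ini}
\int_{\R_\pm}\Big((1+|x|)|q_0-p_\pm|+|q_0'-p_\pm'|+|q_0''-p_\pm''|\Big)dx<\infty .
\ee
Here $p_+$ and $p_-$ are real finite-gap potentials, possibly constant. Their spectra $\Si_+$ and $\Si_-$ may have any number of bands and any mutual position.

The best studied case is the KdV shock problem $p_+=0$, $p_-=-c^2$. Gurevich and Pitaevskii \cite{GP} described the modulated elliptic wave which fills the region $-6c^2t<x<4c^2t$, and Khruslov \cite{Kh} found the train of solitons at its leading edge. The nonlinear steepest descent method \cite{DZ} has led to proofs inside the main regions of the shock and rarefaction problems \cite{AELT,EGKT,EPT}; in the elliptic region they require exponential decay. Egorova, Michor and Teschl \cite{EMT} pointed out that gaps remain between the known domains of validity, and asked how far these domains can be enlarged and how little decay is needed. They covered $x\ge 4c^2t$ for nonresonant data with four moments.

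For general $p_\pm$, the scattering theory was developed in \cite{BET} (see also \cite{Zh}) and the Cauchy problem was solved in \cite{EGT,ET}. Bikbaev and Novokshenov \cite{Bi,BN,No} predicted in the late 1980s that the solution approaches a finite-gap wave whose spectrum follows a self-similar solution of the Whitham equations. Proofs are available for equal backgrounds \cite{MLT}, for the solitons at a leading edge \cite{KK}, and for particular solutions such as the soliton gas of \cite{GGJM}. We know of no proof for general backgrounds, even along a single ray in a modulation region.

We prove this prediction for all $p_\pm$, compute the phases, and close the gaps between the regions. By a solution we mean a real function on $\R\times[0,\infty)$ with continuous derivatives $q_t,q_x,q_{xx},q_{xxx}$ which satisfies \eqref{kdv}, and for which $q$ and $q_x$ are bounded on each strip $0\le t\le t_0$. No decay is assumed for $t>0$. Such a solution exists, for example, if $q_0-p_\pm\in H^4(\R_\pm)$ \cite{Pa}, or under the assumptions of \cite{ET}. To state the results we need some notation. On the real axis, analytic functions always stand for their limits from $\C^+$.

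\smallskip
\emph{Scattering data.} Let $m_\pm(z)=\pm\psi_\pm'(z,0)/\psi_\pm(z,0)$, where $\psi_\pm\in L^2(\R_\pm)$ solves $-\psi''+q_0\psi=z\psi$. After a generic translation of $x$, the Weyl function $m_\pm$ is continuous up to $\R$ except for finitely many simple poles (Lemma~\ref{lem:data}). Let $D_\pm$ be the monic polynomial with these zeros, and set
\be\label{defW}
W=-D_+D_-(m_++m_-),\qquad \rho_\pm=D_\pm^2\im m_\pm,\qquad T_\pm=\frac{2\rho_\pm}{\I W}.
\ee
The zeros of $W$ outside $\Si=\Si_+\cup\Si_-$ form the finite set $\mathcal P$ of eigenvalues. The norming constant of $\la_0\in\mathcal P$ is $\ga(\la_0)=\|\phi\|_{L^2}^{-2}$, where $\phi$ is the eigenfunction with Cauchy data $(D_+,D_+m_+)(\la_0)$ at $x=0$.

\smallskip
\emph{The modulated spectrum.} For $\la\in\R$ put
\[
S^-_\la=\ol{\Si_-\cap(-\infty,\la)},\qquad S^+_\la=\ol{\Si_+\cap(\la,\infty)},\qquad S_\la=S^-_\la\cup S^+_\la .
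\]
The set $S=S_\la$ has edges $E_0<\dots<E_{2N}$ and gaps $G_0=(-\infty,E_0)$, $G_j=(E_{2j-1},E_{2j})$. Let $\kappa=\sqrt{-z}$ with $\re\kappa>0$, and let $Y^2=-\prod_j(z-E_j)$ with $Y\sim\kappa z^N$. The Abelian integrals $\Theta_i(z)=\int_{E_0}^zP_i/Y$, $i=0,1$, with real polynomials $P_i$ of degree $N+i$, are fixed by
\[
\re\Theta_i=0\ \text{ on }S,\qquad \Theta_0=\kappa+o(1),\quad \Theta_1=4\kappa^3+o(1),\quad z\to\infty .
\]
Their imaginary parts are constant on each gap. Define
\[
v_S(E)=\begin{cases}P_1(E)/P_0(E),&E\in S,\\ \re\Theta_1(E)/\re\Theta_0(E),&E\in\R\setminus S,\end{cases}
\qquad v(\la)=v_{S_\la}(\la).
\]
The function $v$ is a decreasing homeomorphism of $\R$ (Lemma~\ref{lem:phase}). To a point $(x,t)$ we assign $\la=v^{-1}(x/t)$, the set $S_\la$, and
\[
\Phi(z)=x\Theta_0(z)-t\Theta_1(z),\qquad \beta(x,t)=\big(\im\Phi|_{G_j}\big)_{j=1}^N,\qquad \omega=\big(\im\Theta_0|_{G_j}\big)_{j=1}^N .
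\]
A point $\la_0\in\Si$ with $\la_0\notin S_{\la_0}$ is called a \emph{front}. Fronts are the band edges at which a band of $S_\la$ shrinks to a point. They form a finite set $\mathcal F$.

\smallskip
\emph{The finite-gap wave.} Let $\la\notin\mathcal P\cup\mathcal F$. Let $\Omega_k$, $k=1,\dots,N$, be the normalized holomorphic differentials: $Y\Omega_k$ is a real polynomial of degree $N-1$ and $\int_{G_j}\Omega_k=\delta_{jk}$ for $j\ge1$. Cauchy's theorem gives $\int_{G_0}\Omega_k=-1$. Put
\be\label{eta}
\eta(E)=\begin{cases}\pm\log|T_\pm(E)|,&E\in S^\pm_\la,\\ \mp\I\arg W(E),&E\notin S_\la,\ \pm(E-\la)>0,\end{cases}
\qquad \Delta_k=\im\int_\R\eta\,\Omega_k\,dE .
\ee
Here $\arg W$ is a continuous argument of $W$ or of $-W$ in $\C^+$. If $\la\notin\Si$ we take the one vanishing at $\la$. Otherwise any choice may be used, since it does not affect $\Delta_k$ modulo $2\pi$. For $\beta\in(\R/\pi\Z)^N$, the real Jacobi inversion problem
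\be\label{jac}
\pi\sum_{j=1}^N\sigma_j\int_{E_{2j-1}}^{\mu_j}\Omega_k\,dE+2\beta_k+\Delta_k\equiv0\pmod{2\pi},\qquad k=1,\dots,N,
\ee
has a unique solution $\mu_j\in\ol{G_j}$, $\sigma_j=\pm1$, where the two signs are identified at the edges. This solution depends smoothly on $\beta$ (see \cite{GH,SY}). We set
\[
Q_\la(\beta)=\sum_{j=0}^{2N}E_j-2\sum_{j=1}^N\mu_j .
\]
For frozen $\la$, the function $Q_\la(\beta(x,t))$ is a finite-gap solution of \eqref{kdv} with spectrum $S_\la$.

\smallskip
\emph{Solitons.} Let $B_\mu$ be the holomorphic function in $\C^+$ for which $-\log|B_\mu|$ is the Green function of $\C\setminus S$ with pole $\mu$, and $\log B_\mu\to0$ as $z\to-\infty$. At an edge $\mu$ we put $B_\mu=1$. Let
\be\label{delta}
\log\delta(z)=\frac{Y(z)}{\pi}\int_\R\im\bigg(\frac{\eta-\I\sum_k\Delta_k\mathbf 1_{G_k}}{Y}\bigg)\frac{dE}{E-z},\qquad
\Psi^\pm(z,\beta)=\bigg|\frac{W\delta^{\pm1}}{2Y}\prod_{j=1}^N(z-\mu_j)B_{\mu_j}^{\pm\sigma_j}\bigg| .
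\ee
For $\la_0\in(\mathcal P\cup\mathcal F)\setminus\Si_\pm$ we evaluate these objects at $\la=\la_0\mp0$ and define
\be\label{Qsol}
Q^\pm_{\la_0}(\beta,\ga)=Q_\la(\beta)-2\pa_y^2\log\bigg(\frac1\ga\pm\int_y^{\pm\infty}\Psi^\pm(\la_0,\beta+s\omega)\,\E^{\mp2s\re\Theta_0(\la_0)}ds\bigg)\bigg|_{y=0}.
\ee
This is one soliton with eigenvalue $\la_0$ on the background $Q_\la$. The value $\Psi^\pm(\la_0,\beta)$ is well defined, since $W\delta^{\pm1}$ has constant argument near $\la_0$, and it is smooth in $\beta$. Hence $Q^\pm_{\la_0}$ is continuous on $(\R/\pi\Z)^N\times[0,\infty]$, with $Q^\pm_{\la_0}(\beta,0)=Q_\la(\beta)$.

\begin{theorem}\label{thm1}
Let $q$ be a solution of \eqref{kdv}, \eqref{ini}, let $\varepsilon>0$ be small, and let $\la=v^{-1}(x/t)$. As $t\to\infty$,
\be\label{as1}
q(x,t)=Q_\la\big(\beta(x,t)\big)+o(1)
\ee
uniformly in all $x$ for which $\dist(\la,\mathcal P)\ge\varepsilon$ and either $\la\notin\Si$ or $\dist(\la,\mathcal F)\ge\varepsilon$. For each $\la_0\in\mathcal P$,
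\be\label{as2}
q(x,t)=Q^+_{\la_0}\Big(\beta(x,t),\ \ga(\la_0)\E^{-2\re\Phi(\la_0)}\Big)+o(1)
\ee
uniformly for $|\la-\la_0|\le\varepsilon$.
\end{theorem}

Resonances and common edges of $\Si_+$ and $\Si_-$ are allowed here. What is left out are arbitrarily thin sectors in which $S_\la$ has a short band. We call a front $\la_0$ \emph{regular} if, for one choice of sign, $\la_0\notin\Si_\pm$ and
\be\label{reg}
w(E):=\frac{\rho_\mp(E)}{\pi|W(E)|^2}=w_0|E-\la_0|^\alpha(1+o(1)),\qquad E\to\la_0\pm0,
\ee
with $w_0>0$ and $\alpha>-1$. Every front which is not a common edge and is nonresonant, $W(\la_0)\ne0$, is regular with $\alpha=\frac12$. A resonance $W\sim C\sqrt{z-\la_0}$ gives $\alpha=-\frac12$.

\begin{theorem}\label{thm2}
Let $\la_0\notin\Si_\pm$ be a regular front. For small $\pm(\la-\la_0)>0$ write $S_\la=S_{\la_0}\cup I$, where $I$ is the interval between $\la_0$ and $\la$. Put
\[
\nu=\tfrac1\pi|\Phi(\la)-\Phi(\la_0)|,\qquad l=\max\{0,\lfloor\nu-\tfrac\alpha2\rfloor\},\qquad a=\big(v(\la_0)\Theta_0'-\Theta_1'\big)(\la_0)>0,
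\]
\be\label{gaj}
\ga_j=w_0\,j!\,\Gamma(j+\alpha+1)\Big(\frac\E\nu\Big)^{2\nu}(2at)^{2\nu-2j-\alpha-1},\qquad
\hat\beta_j=\im\big(\Phi\pm(\nu-l)\log B_{\la_0}\big)\big|_{G_j\setminus I}\bmod\pi .
\ee
Here $\Phi$ belongs to $S_\la$, while $\Theta_i$, $B_{\la_0}$ and $G_j$ belong to $S_{\la_0}$. Then
\be\label{as3}
q(x,t)=Q^\pm_{\la_0}\Big(\hat\beta,\ \ga_l\,|B_{\la_0}'(\la_0)|^{2(l-\nu)}\Big)+o(1)
\ee
as $t\to\infty$ and $\la\to\la_0\pm0$, with no relation between the two rates.
\end{theorem}

The solitons of this train sit where $\nu\approx l+\frac{\alpha+1}2$. Bounded $\nu$ corresponds to Khruslov's logarithmic region, and $1\ll\nu\ll t$ joins it to the modulated wave. Letting $\varepsilon$ tend to zero slowly in Theorem~\ref{thm1}, we obtain:

\begin{corollary}[The whole line]
Suppose that all fronts are regular. Let $q^{as}$ be the leading term of \eqref{as3} when $0<\pm(\la-\la_0)<\varepsilon(t)$ for a front $\la_0\notin\Si_\pm$, and that of \eqref{as1} or \eqref{as2} elsewhere, with one-sided limits on the dividing lines. If $\varepsilon(t)\to0$ slowly enough, then
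\[
\sup_{x\in\R}|q(x,t)-q^{as}(x,t)|\to0,\qquad t\to\infty .
\]
\end{corollary}

In the shock problem $v(0)=-6c^2$, and the only front is $-c^2$, with $v(-c^2)=4c^2$. In the rarefaction problem there is no front. We obtain no rate of convergence, so the error bounds of \cite{EMT,EPT} are sharper where they apply, and we make no claim inside the thin sectors at irregular fronts.

The proof deforms no contours. Its main step is an $H^2$ bound for the Weyl solutions which is uniform in $x$ and $t$ (Lemma~\ref{lem:apriori}). We then pass to weak limits, in which the reflection terms disappear. The multipliers in that lemma are a form of the discretization of potentials used for orthogonal polynomials with varying weights \cite{To}. The idea that a priori bounds can replace local parametrices is due to Piorkowski \cite{Pi}, and the Hardy space treatment of the model problem follows \cite{SY,Wi}. Laguerre polynomials were used at the leading edge of the mKdV shock by Bertola and Minakov \cite{BM}. Theorem~\ref{thm1} is proved in Sections~\ref{sec2} and \ref{sec3}, and Theorem~\ref{thm2} in Section~\ref{sec4}.

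\section{From the scattering problem to the model problem}\label{sec2}

\subsection{Properties of the scattering data and the Weyl solutions}

The first lemma is standard (cf.\ \cite{BET}). We indicate why \eqref{ini} is enough.

\begin{lemma}\label{lem:data}
After a generic translation of $x$ the following holds.
\begin{enumerate}
\item The function $m_\pm$ is continuous in $\ol{\C^+}$ and real on $\R\setminus\Si_\pm$, apart from finitely many simple poles in $\R\setminus\Si_\pm$, none of which is an edge of $\Si_\mp$. Moreover, $\rho_\pm>0$ inside $\Si_\pm$, and $\rho_\pm(E)\sim C|E-E'|^{1/2}$, $C>0$, as $E\in\Si_\pm$ tends to an edge $E'$.
\item $m_\pm=-\kappa+O(1)$ as $z\to\infty$ in $\ol{\C^+}$, and $m_\pm(k^2)=\I k+\frac{q_0(0)}{2\I k}+O(k^{-2})$ as $k\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $m_+$, let $u=q_0-p_+$, and let $\Theta_0$ belong to $\Si_+$. Locally on the Riemann surface of $\Si_+$, the Baker--Akhiezer function of $p_+$ can be normalized as $\psi^0=\E^{-x\Theta_0}U\not\equiv0$, with $U$ and $U_x$ holomorphic in the local parameter and bounded in $x$. The Wronskian of its two branches vanishes only at the edges, and there to first order \cite{GH}. So the Cauchy function of $p_+$ is $O\big((1+|x-y|)\E^{|x-y|\re\Theta_0}\big)$, locally uniformly in $z$. With a first moment, the Volterra series for the Jost solution $\phi\sim\psi^0$ therefore converges locally uniformly in $\ol{\C^+}$, edges included, and $\phi\not\equiv0$.

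Choose the origin so that $\phi(E',0)\ne0$ at all edges $E'$ of $\Si_+$ and $\Si_-$. Then the poles of $m_+=\phi'(0)/\phi(0)$ cannot accumulate. On $\Si_+$ we have $|\phi(0)|^2\im m_+=\im(\ol{\psi^0}\psi^{0\prime})$. This gives (1).

For large $z$ the same series has relative correction $O(\kappa^{-1})$, which gives the first claim in (2). For $z=k^2$ put
\[
\hat m=m^0+\frac{u}{2\I k}+\frac{u'}{4k^2},\qquad m^0=\frac{\psi^{0\prime}}{\psi^0}=\I k+\frac{p_+}{2\I k}+O(k^{-2}).
\]
Then $\hat m'+\hat m^2-q_0+k^2=O(k^{-2})$ in $L^1(\R_+)$, and $|\hat\psi|\asymp1$ for $\hat\psi=\exp\int_0^x\hat m$. The Wronskian of $\hat\psi$ and $\phi$ vanishes at $+\infty$, so it is $O(k^{-2})$ at $x=0$. Thus $m_+=\hat m(0)+O(k^{-2})$.
\end{proof}

In each gap of $\Si$ the zeros and poles of $m_++m_-$ interlace, so $\mathcal P$ is finite. Let $\mathcal E$ consist of the edges of $\Si_\pm$, the poles of $m_\pm$ and the eigenvalues. Fix $b$ with $\mathcal E\subset(1-b,b-1)$.

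Equation \eqref{kdv} is the compatibility condition of the Lax system
\be\label{lax}
\psi_{xx}=(q-z)\psi,\qquad \psi_t=(4z+2q)\psi_x-q_x\psi .
\ee
Let $\mathsf c,\mathsf s$ be its solutions with Cauchy data $(1,0)$ and $(0,1)$ at $x=t=0$. For fixed $(x,t)$ they are real entire functions of $z$ of order at most $3/2$. Put
\[
\phi_\pm(z,x,t)=D_\pm(\mathsf c\pm m_\pm\mathsf s),\qquad g(z,x,t)=\frac{\phi_+\phi_-}{W},\qquad g_0(z)=g(z,0,0).
\]
The function $\phi_\pm$ is continuous in $\ol{\C^+}$ and is \emph{real holomorphic} on $\R\setminus\Si_\pm$, that is, it extends holomorphically across this set and is real there. Wronskians of solutions of \eqref{lax} do not depend on $x$ and $t$, and $\phi_+\phi_-'-\phi_+'\phi_-=W$. Since $\mathsf c,\mathsf s$ are real on $\R$, direct computation gives
\begin{align}
&T_\pm\phi_\mp=\ol{\phi_\pm}+R_\pm\phi_\pm\ \text{ on }\Si_\pm,\qquad R_\pm=-\frac{\ol{m_\pm}+m_\mp}{m_++m_-},\quad |R_\pm|\le1,\label{scat}\\
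&|W|^2\im g=\rho_-|\phi_+|^2+\rho_+|\phi_-|^2\ \text{ on }\R,\qquad \im\frac{\phi_\pm}W=\frac{\rho_\pm\phi_\mp}{|W|^2}\ \text{ on }\Si_\pm\setminus\Si_\mp,\label{img}\\
&\frac{\phi_-}{W}=\frac{\mathsf s}{D_+}+\frac{g_0\,\phi_+}{D_+^2}.\label{split}
\end{align}

The next lemma uses the conservation of $|R_+|$ (cf.\ \cite{Re}) and the trace formula of \cite{GS}.

\begin{lemma}\label{lem:comp}
For $z\in\C^+$ and $t\ge0$ we have $\phi_\pm(z,\cdot,t)\in L^2(\R_\pm)$, so that $g$ is the diagonal Green function of $q(\cdot,t)$. The solution $q$ is bounded on $\R\times[0,\infty)$. Every sequence $q(x_n+\cdot,t_n)$ has a subsequence which converges locally uniformly, together with its Weyl functions.
\end{lemma}

\begin{proof}
By \eqref{lax}, $\varrho=|\phi_+|^2$ satisfies $\varrho_t=2\varrho_{xxx}+((12\re z-6q)\varrho)_x$. Integrate against a smoothed version of $\exp(-K\dist(x,[0,n]))$ with $K$ large, apply Gronwall's inequality, and let $n\to\infty$. This gives $\phi_+\in L^2(\R_+)$, and $\phi_-$ is treated in the same way.

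Thus $g$ is a Herglotz function, positive on $(-\infty,-b)$. By \eqref{scat}, $g=\frac{\I}{2\rho_+}(|\phi_+|^2+R_+\phi_+^2)$ on $\Si_+$. Hence, by Lemma~\ref{lem:data}\,(2),
\be\label{tail}
|\arg g(E,x,t)-\tfrac\pi2|\le\arcsin|R_+(E)|=O(E^{-3/2}),\qquad E\to+\infty .
\ee
For any bounded continuous potential,
\be\label{gas}
g=\frac1{2\kappa}\Big(1+\frac{q}{2z}+o(z^{-1})\Big),\qquad z\to-\infty .
\ee
Comparing this with the exponential Herglotz representation of $g$, we get
\be\label{trace}
q(x,t)=-b+\int_{-b}^\infty\Big(1-\frac2\pi\arg g(E,x,t)\Big)dE .
\ee
So $q$ is bounded. Along a subsequence, $q(x_n+\cdot,t_n)$ converges weakly-$*$ in $L^\infty$. Then the Weyl functions and $g(z,x_n+y,t_n)$ converge locally uniformly in $(z,y)\in\C^+\times\R$. If $y_n\to y$, it follows that $\arg g(\cdot,x_n+y_n,t_n)$ has a weak-$*$ limit depending only on $y$. Now \eqref{tail} and \eqref{trace} give locally uniform convergence.
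\end{proof}

\subsection{Properties of the phase function}

Write $\Phi=tf$, where $f=v(\la)\Theta_0-\Theta_1$, and let $V=\re f$. The family $S_\la$ is the self-similar Whitham solution of \cite{Bi,BN}. We prove the properties of it that we need.

\begin{lemma}\label{lem:phase}
\begin{enumerate}
\item $(E-\la)V(E)>0$ for real $E\notin S_\la\cup\{\la\}$, and $f'(\la)>0$ if $\la\notin S_\la$. In particular, $\pm V\le0$ on $\Si_\pm$.
\item If $(E-2d,E+2d)\subset S^\pm_\la$ and $d\le\frac12$, then $\pm V(z)\ge c_0(\im z)^3$ for $z\in\ol{\C^+}$, $|z-E|\le d$. The constant $c_0>0$ is uniform in $\la$, $d$ and bounded $E$.
\item The function $v$ is a decreasing homeomorphism of $\R$, and $f$ depends continuously on $\la$, locally uniformly in $\ol{\C^+}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Rolle's theorem, $P_0=-\frac12\prod(z-z_j^0)$ with $z^0_j\in G_j$. So $-\Theta_0'$ is a Herglotz function and $\re\Theta_0>0$ off $S$. Likewise the polynomial $Yf'$, of degree $N+1$, has a zero $z_j$ in each bounded gap. If $\la\in S$, its remaining zero is $\la'=\la$. If $\la\in G_j$, then $V(\la)=0$, and the remaining zero $\la'$ lies in $G_j$. We may label the zeros so that $\la<\la'$, and $z_j<\la$ if $j\ge1$. In all cases
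\be\label{fprime}
f'(z)=-12(z-\la')H(z),\qquad H(z)=\frac{\prod_j(z-z_j)}{2Y(z)},
\ee
and $H$ is a Herglotz function. The signs of $f'$ in the gaps give (1).

(2) Let $E'\in S^\pm_\la$ and $\tilde V=\re(v_S(E')\Theta_0-\Theta_1)$, with the same set $S=S_\la$. Formula \eqref{fprime} applies to this function with $\la'=E'$ and some Herglotz function $\tilde H$. On the ray $z=E'+r\E^{\I\pi/2\mp\I\pi/4}$ it gives $\pm\pa_r\tilde V=12r\im\tilde H$. On bounded sets $\im\tilde H\ge c\im z$, because $\im\tilde H$ is uniformly bounded below on $[b+1,b+2]$. So $\pm\tilde V\ge c_0(\im z)^3$ on the ray for $r\le1$. Finally, $V-\tilde V=(v(\la)-v_S(E'))\re\Theta_0$, and
\[
\pm\big(v(\la)-v_S(E')\big)=\pm12(E'-\la')\prod_j\frac{E'-z_j}{E'-z_j^0}\ge0 .
\]
The rays with $|E'-E|<2d$ cover the half-disc.

(3) Let $\la_n\to\la_*$ from one side. If $\Si_+$ and $\Si_-$ agree on that side, then $S_{\la_n}=S_{\la_*}$, and $v_S$ is continuous by l'H\^opital's rule. Otherwise $\la_n$ is an edge of $S_{\la_n}$ and the other edges are fixed. By \eqref{fprime}, $|f_n'|\le C\dist(z,\mathcal E)^{-1/2}$ on bounded sets, and the expansion at infinity shows that $v(\la_n)$ is bounded. Pass to a subsequence along which the $z_j$ converge and $v(\la_n)\to\xi$. Then $f_n$ converges locally uniformly to $\xi\Theta_0-\Theta_1$, formed with $S_{\la_*}$, because the normalization conditions pass to the limit.

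The real part of this limit vanishes at $\la_*$, so $\xi=v(\la_*)$ if $\la_*\notin S_{\la_*}$. If $\la_*\in S_{\la_*}$, the factor $z-\la_*$ survives in \eqref{fprime}, since the edges of a closing gap cancel against its own zero $z_j$. Again $\xi=v(\la_*)$. This proves continuity.

To prove injectivity, extend $V$ by $V(\ol z)=V(z)$. By \eqref{fprime}, $V$ is subharmonic off $S_\la^-$ and superharmonic off $S_\la^+$. Suppose $v(\la_1)=v(\la_2)$. By (1), the open set $\{V_1>V_2\}$ meets neither $S^-_{\la_1}$ nor $S^+_{\la_2}$. So $V_1-V_2$ is subharmonic there, and it tends to zero at infinity. Hence the set is empty, and $V_1=V_2$ by symmetry. The signs in (1) and (2) then force $\la_1=\la_2$. Finally, $S_\la$ is fixed for $\pm\la>b$, and $v(\la)\to\mp\infty$ as $\la\to\pm\infty$.
\end{proof}

\subsection{Estimates for the Weyl solutions}

We use two elementary facts about a disc of radius $d$ centered at $E\in\R$.
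\begin{itemize}
\item[(F1)] Let $h$ be holomorphic in the upper half-disc, with $|\im h|\le C$ and $\im h$ a.e.\ constant on the diameter. Then $|h(E)-h(E+\I d/2)|\le C'$, where $C'$ depends only on $C$.
\item[(F2)] Functions holomorphic in the closed disc and bounded by $C|\im z|^{-K}$ on its boundary are uniformly bounded on each smaller disc.
\end{itemize}
The first follows from reflection and Cauchy's estimate. For the second, multiply by $((z-E)^2-d^2)^K$ and use the maximum principle.

Given $(x,t)$, let $\la^b$ be the point of $[-b,b]$ nearest to $\la$, and put
\[
\Pi(z)=(z-\la^b)\prod_{E\in\mathcal E}(z-E),\qquad u_\pm(z,y)=\phi_\pm(z,x+y,t)\,\E^{\pm\Phi(z)} .
\]

\begin{lemma}\label{lem:apriori}
There are constants $C,K,M$ such that for all $t\ge1$ and $x,y\in\R$,
\be\label{apriori}
\Big\|\Pi(z)^K(z+\I)^{-M}\E^{\pm y\sqrt{b-z}}\,u_\pm(z,y)\Big\|_{H^2(\C^+)}\le C\E^{C|y|}.
\ee
\end{lemma}

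\begin{proof}
We treat $u=\E^{y\sqrt{b-z}}u_+$. For $u_-$, interchange $+$ and $-$ and replace $\Phi$, $y$ by $-\Phi$, $-y$.

\emph{Step 1: $\tilde u=(z+\I)^{-M_0}u\in H^2$ for a fixed $M_0$.} In this step constants may depend on $x,y,t$. Since $q$ and $q_x$ are bounded, the Riccati equation gives $\phi_+'/\phi_+=-\kappa-\frac q{2\kappa}+O(\kappa^{-2})$ as $z\to\infty$ with $\frac\pi4\le\arg z\le\pi$. By \eqref{lax}, $\pa_t\log\phi_+=4\kappa^3+O(1)$, and so $u=O(D_+)$ in this sector. For $E>b$ we have $|u|^2\le|W|^2\im g/\rho_-$ by \eqref{img}. Moreover, by Lemma~\ref{lem:comp},
\be\label{gint}
\int_\R\frac{\im g(E,x,t)}{1+E^2}\,dE\le\pi\im g(\I,x,t)\le C
\ee
uniformly in $x$ and $t$. Thus for large $M_0$, $\tilde u$ is bounded in the sector and lies in $L^2(\R)$. The average $\frac1h\int_0^h\tilde u(z+s)ds$ is bounded on $\R$ and on $\I\R_+$, and has order at most $3/2$. By the Phragm\'en--Lindel\"of principle it is bounded in $\C^+$. So its $H^2$ norm is at most $\|\tilde u\|_{L^2}$. Now let $h\to0$.

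\emph{Step 2: multipliers.} Let $J=\Si_+\setminus\Si_-$. Put $\theta_{1}=\theta_{-1}=0$ on $S\cap\Si_-$. On the rest of $\R$ define
\[
\theta_1\in(-\tfrac\pi2,\tfrac\pi2],\qquad\theta_{-1}\in(-\pi,0],\qquad\theta_{1}\equiv\theta_{-1}\equiv-\im\Phi\pmod\pi .
\]
Both functions vanish outside $[-b,b]$ and are constant on the gaps of $S$. Let
\[
Z_0(z)=\exp\Big(-\frac1\pi\int_J\frac{\arg W(E)}{E-z}dE\Big),\qquad Z_\epsilon(z)=\exp\Big(\frac1\pi\int_\R\frac{\theta_\epsilon(E)}{E-z}dE\Big),\quad\epsilon=\pm1 .
\]
Then $Z_0$ is real off $J$, $Z_0W$ is real on $J$, and $Z_\epsilon\E^\Phi$ is real off $S\cap\Si_-$. We claim that a.e.\ on $\R$, uniformly in $x$ and $t\ge1$,
\be\label{Zest}
C^{-1}\min(1,|\Pi|)^{K_0}\le\max_{\epsilon=\pm1}|Z_0Z_\epsilon|\le C\min(1,|\Pi|)^{-K_0}.
\ee
This is clear for $|E|>b+1$. For other $E$, let $2d$ be the smaller of $1$ and the distance from $E$ to the zeros of $\Pi$, so that $d\ge c|\Pi(E)|$. At the point $E+\I d/2$ the functions $Z_0$, $Z_\epsilon$, $W$ and their reciprocals are bounded by a fixed power of $1/d$. Fact (F1) transfers these bounds to $E$ for $Z_0$ off $J$, for $Z_0W$ on $J$, and for $Z_\epsilon$ off $S\setminus\Si_-$. On $J$ we also have $|D_-/D_+|\rho_+\le|W|\le C$.

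It remains to consider $Z_\epsilon$ at $E\in S\setminus\Si_-\subset S^+_\la$, where $\theta_\epsilon$ is a rapidly varying sawtooth. There
\[
\theta_1=\arg(1+\E^{-2\Phi}),\qquad\theta_{-1}=\arg(1-\E^{-2\Phi})-\tfrac\pi2 .
\]
By Lemma~\ref{lem:phase}\,(2), the function $1+\epsilon\E^{-2\Phi}$ has positive real part in the half-disc, and at $E+\I d/2$ its modulus lies between $cd^3$ and $2$. So (F1) applies to $\log Z_\epsilon-\log(1+\epsilon\E^{-2\Phi})$. Hence $|Z_\epsilon(E)|$ equals $|1+\epsilon\E^{-2\Phi(E)}|$ up to fixed powers of $d$. The larger of these two numbers lies in $[1,2]$, and \eqref{Zest} follows.

\emph{Step 3.} For a large fixed $M_1$ let
\[
F_\epsilon=\Pi^{K_0+1}\big(1+\sqrt{b-z}\big)^{-M_1}Z_0Z_\epsilon\,u .
\]
The multipliers are outer functions, so $F_\epsilon\in H^2$ by Step 1 and \eqref{Zest}. We estimate $\im F_\epsilon$ on $\R$, with $g=g(E,x+y,t)$.
\begin{itemize}
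\item On $S\cap\Si_-$ we have $|\E^\Phi|=1$ and $|\phi_+|^2\le|W|^2\im g/\rho_-$, and $\Pi^2/\rho_-$ is locally bounded.
\item On $J$ the factor $Z_\epsilon\E^\Phi$ is real, and $|\E^\Phi|\le1$ by Lemma~\ref{lem:phase}\,(1). By \eqref{img},
\[
|\im(Z_0\phi_+)|^2=|Z_0W|^2\,|\im(\phi_+/W)|^2=|Z_0|^2\rho_+\im g .
\]
\item The rest of $\R$ lies outside $\Si_+$, up to finitely many points. There $F_\epsilon$ is real.
\end{itemize}
In every case $|\im F_\epsilon|^2\le C\E^{C|y|}\im g/(1+E^2)$. For $F\in H^2$ one has $\int_\R F^2=0$, and so $\|F\|^2=2\|\im F\|^2$. Thus \eqref{gint} bounds both $F_1$ and $F_{-1}$ in $H^2$. The lower bound in \eqref{Zest} and Step 1 now give \eqref{apriori}.
\end{proof}

\subsection{Passage to the limit}

Let $\mathcal H^p$ denote the Hardy space of the disc transferred to $\C^+$ by a M\"obius map, and let $\mathcal N=\bigcup_{p>0}\mathcal H^p$. This is an algebra. It contains $H^2(\C^+)$, all Herglotz functions, and all rational functions with real poles.

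\begin{theorem}\label{thm:limit}
Let $t_n\to\infty$ and $x_n\in\R$, and mark the objects belonging to $(x_n,t_n)$ by $n$. Along a subsequence, $\la_n\to\la_*\in[-\infty,\infty]$, and
\[
q(x_n+y,t_n)\to\tilde q(y),\qquad u^n_\pm(z,y)\to u_\pm(z,y)
\]
locally uniformly. On each component $G$ of $\R\setminus(S_{\la_*}\cup\{\la_*\})$, $\im\Phi_n$ tends to a constant $\beta_G$ modulo $2\pi$. For every $y$ the limits satisfy:
\begin{itemize}
\item[(M1)] $u_\pm$ are Weyl solutions of the bounded continuous potential $\tilde q$ with Wronskian $W$, and $\E^{\pm y\Theta_0}u_\pm\in\mathcal N$.
\item[(M2)] $T_\pm u_\mp=\ol{u_\pm}$ a.e.\ on $S_{\la_*}^\pm$.
\item[(M3)] If $\pm(E-\la_*)>0$ on $G$, then
\be\label{defU}
U_\pm=\E^{\mp\I\beta_G}u_\pm,\qquad U_\mp=\E^{\pm\I\beta_G}u_\mp/W
\ee
are real holomorphic on $G$.
\end{itemize}
\end{theorem}

\begin{proof}
Lemmas~\ref{lem:comp} and \ref{lem:apriori} give the subsequence and (M1), since $\Theta_0-\sqrt{b-z}$ is bounded. They also show that $u^n_\pm\to u_\pm$ weakly in $L^2$ on compact sets away from the limiting zeros of $\Pi$, and that $|u_\pm^n|\le C(\im z)^{-K'}$ on bounded sets. We prove (M2) and (M3) for the upper signs.

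On $S^+_{\la_n}$, relation \eqref{scat} reads
\[
T_+u_-^n=\ol{u_+^n}+R_+F_n,\qquad F_n=\E^{-2\Phi_n}u_+^n .
\]
Take a small disc centered inside $S^+_{\la_*}$, away from the limiting zeros of $\Pi$. In its upper half, $|F_n|\le C(\im z)^{-1/2}\exp(-2c_0t_n(\im z)^3)$ by \eqref{apriori} and Lemma~\ref{lem:phase}\,(2). For smooth $\varphi$ supported in the disc, Stokes' formula gives
\[
\int_\R F_n\varphi\,dE=2\I\iint_{\C^+}F_n\,\ol\pa\varphi\to0 .
\]
As $F_n$ is bounded in $L^2$, it tends to zero weakly, and so does $R_+F_n$. This proves (M2).

Define $U^n_\pm$ by \eqref{defU} with $u_\pm^n$ and $\beta_n=\im\Phi_n|_G$. Near a compact part of $G$, the function $\Lambda_n=\Phi_n-\I\beta_n$ is real holomorphic and $\re\Lambda_n\to+\infty$, by Lemma~\ref{lem:phase}. The functions $U_+^n=\phi_+\E^{\Lambda_n}$ are real holomorphic there, and bounded by (F2). This proves the claim for $U_+$. By \eqref{split},
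\[
D_+U_-^n=\mathsf s\,\E^{-\Lambda_n}+g_0D_+^{-1}U_+^n\E^{-2\Lambda_n}.
\]
The last term is $o(1)(\im z)^{-2}$. By (F2), $\mathsf s\,\E^{-\Lambda_n}$ converges near $G$ to a real holomorphic extension of $D_+U_-$. At a zero of $D_+$, $\mathsf s$ is a fixed multiple of $\phi_+=U_+^n\E^{-\Lambda_n}$, so this extension vanishes there. Hence $U_-$ is holomorphic.
\end{proof}

\section{Solution of the model problem and asymptotic analysis}\label{sec3}

Let $\la\in(-\infty,\infty]\setminus(\mathcal P\cup\mathcal F)$. The \emph{model problem with data $(\la,\beta)$} consists of (M1)--(M3) with $\la_*=\la$, where $\beta_G\equiv\beta_j$ modulo $\pi$ for $G\subset G_j$, and $\beta_0=0$. If $\la\in G_j$, we also require $\E^{\mp\I\beta_j}u_\pm$ to be real holomorphic at $\la$. The position of $\la$ within a component of $\R\setminus(\Si\cup\mathcal P)$ affects neither this problem nor $Q_\la$.

\begin{lemma}\label{lem:model}
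Any solution of the model problem satisfies
\[
\tilde q(y)=Q_\la(\beta+y\omega),\qquad|u_\pm(z,y)|^2=\Psi^\pm(z,\beta+y\omega)\,\E^{\mp2y\re\Theta_0(z)} .
\]
\end{lemma}

\begin{proof}
Replacing $u_\pm$ by $\E^{\pm y\Theta_0}u_\pm$ replaces $\beta$ by $\beta+y\omega$, so we may take $y=0$. The diagonal Green function $\tilde g=u_+u_-/W$ is purely imaginary a.e.\ on $S$, by (M2) and \eqref{defW}. On the gaps it equals $U_+U_-$ and is real holomorphic. Its exponential Herglotz representation and \eqref{gas} therefore give
\be\label{tg}
\tilde g(z)=\frac{\prod_j(z-\mu_j)}{2Y(z)},\quad\mu_j\in\ol{G_j},\qquad \tilde q(0)=\sum_jE_j-2\sum_j\mu_j .
\ee
If $\mu_j\in G_j$, exactly one of the factors $U_\pm$ vanishes there. We put $\sigma_j=\pm1$ accordingly.

Since $1/u_\pm=u_\mp/(W\tilde g)\in\mathcal N$, the function $h=\log(u_+/u_-)$ belongs to $\mathcal H^p$ for all $p<\infty$. By (M2), $\re h=\eta$ on $S$. On $G_j$ we have $u_+/u_-=\E^{2\I\beta_j}W^{\mp1}U_+/U_-$ for $\pm(E-\la)>0$. The quotient $U_+/U_-$ has the sign of $\tilde g$, and its only zero or pole is $\mu_j$. Hence
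\be\label{imh}
\im h=\im\eta+2\beta_j+\pi\sigma_j\mathbf 1_{\{E<\mu_j\}}+\pi n_j\quad\text{on }G_j,
\ee
with integers $n_j$ of equal parity, and without the third term for $j=0$. If $\la\in G_j$, the same $n_j$ serves on both sides of $\la$, because $\arg W(\la)=0$.

We have $(z+\I)^2\Omega_k\in\mathcal H^p$ for $p<2$. Thus $h\Omega_k\in H^1(\C^+)$ and $\int_\R h\Omega_k\,dE=0$. The imaginary part of this identity is
\[
\Delta_k+2\beta_k+\pi\sum_j\sigma_j\int_{E_{2j-1}}^{\mu_j}\Omega_k\,dE+\pi(n_k-n_0)=0 .
\]
This is \eqref{jac}, so $\tilde q(0)=Q_\la(\beta)$.

Next let $\hat h=h-\sum_j\sigma_j\log B_{\mu_j}-\I\pi n_0$. Then $\re\hat h=\eta$ on $S$. By \eqref{imh}, $\im\hat h=\im\eta+c_j$ on $G_j$, with constants $c_j$ and $c_0=0$. From $\int\hat h\Omega_k=0$ we get $c_k=-\Delta_k$. Since $\hat h/((z+\I)Y)\in H^1(\C^+)$, the function $\hat h/Y$ is the Cauchy integral of $\frac1\pi\im(\hat h/Y)$. So $\hat h=\log\delta$. Together with $u_\pm^2=W\tilde g\,\E^{\pm h}$ and \eqref{tg}, this gives the second formula.
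\end{proof}

Now let $\la_0\in(\mathcal P\cup\mathcal F)\setminus\Si_\pm$ and $\ga\in[0,\infty]$. The \emph{soliton model problem with data $(\la_0,\beta,\ga)$} is the model problem for $\la=\la_0\mp0$, except that $U_\mp$ may have a simple pole at $\la_0$, with
\be\label{pole}
\lim_{z\to\la_0}(\la_0-z)U_\mp(z,y)=\ga\,U_\pm(\la_0,y).
\ee
For $\ga=\infty$ this means $U_\pm(\la_0,y)=0$.

\begin{lemma}\label{lem:sol}
Any solution of the soliton model problem satisfies $\tilde q(0)=Q^\pm_{\la_0}(\beta,\ga)$.
\end{lemma}

\begin{proof}
We take the upper signs; the other case follows by reflection in $y$. For $\ga=0$ this is Lemma~\ref{lem:model}, so let $\ga>0$. We remove the pole by double commutation \cite{GT}.

Put $X=(\la_0-z)U_-$ and $\chi(y)=X(\la_0,y)$. Then $\chi\not\equiv0$, since the Wronskian of $U_+$ and $U_-$ equals $1$. Locally in $z$, the derivative of a solution is a combination of its values at two points, with real holomorphic coefficients. So (M2), (M3) and \eqref{pole} also hold for the $y$-derivatives. In particular,
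\[
\int_{-\infty}^y|X|^2=-\frac{\im(\ol XX')}{\im z},\qquad\int_y^\infty|U_+|^2=\frac{\im(\ol{U_+}U_+')}{\im z}
\]
stay bounded as $z\to\la_0$. Hence $X$ and $U_+$ converge weakly in $L^2$ on these half-lines, and $\tau(y)=\int_{-\infty}^y\chi^2$ is finite. The principal part of $\tilde g$ at $\la_0$ is $\ga^{-1}\chi^2/(\la_0-z)$. So $\tau(+\infty)=\ga$; this includes $\ga=\infty$, when $\la_0$ is not an eigenvalue.

For a solution $u$ with spectral parameter $z$ put
\[
\mathcal I[u]=\frac{\chi u'-\chi'u}{\la_0-z},\qquad\hat u=u-\frac\chi\tau\,\mathcal I[u].
\]
Then $\mathcal I[u]'=\chi u$. The function $\hat u$ solves the equation with potential $p=\tilde q-2(\log\tau)''$, and Wronskians are preserved. Since $\chi^2+\chi'^2\le C\tau$, the potential $p$ is bounded and $\hat u_\pm$ are its Weyl solutions. The coefficients of the transformation are real rational functions of $z$, and $u_\pm'/u_\pm\in\mathcal N$. So $\hat u_\pm$ satisfy (M1)--(M3), except possibly at $\la_0$.

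At $z=\la_0$ we have $\mathcal I[X]=\tau$, so $\hat X=0$ and $\hat U_-$ is holomorphic. Moreover, $\mathcal I[U_+]=\tau/\ga-1$ at $z=\la_0$. For $\ga<\infty$ this follows from $\mathcal I[U_+]=-\int_y^\infty\chi U_+$, and for $\ga=\infty$ from the Wronskian of $U_+$ and $U_-$. Thus $\hat U_+$ is holomorphic too, and $\hat U_+(\la_0,y)=\chi/\tau$.

Lemma~\ref{lem:model} now gives
\[
p(y)=Q_\la(\beta+y\omega),\qquad(\chi/\tau)^2=\Psi^+(\la_0,\beta+y\omega)\E^{-2y\re\Theta_0(\la_0)}.
\]
Since $1/\tau=1/\ga+\int_y^\infty(\chi/\tau)^2$ and $\tilde q=p-2(\log\tau^{-1})''$, we arrive at \eqref{Qsol}.
\end{proof}

One more observation is needed near fronts. Let $F$ be holomorphic in the upper half of a disc centered at $\la_0$. We say that $F$ \emph{has density} $\varphi\in L^1$ if $F-\int\frac{\varphi(E)}{E-z}dE$ is real holomorphic in the disc. Multiplying $F$ by a real holomorphic function multiplies its density by that function. From (F2) we obtain:
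\begin{itemize}
\item[(F3)] Let $F_n\to F$, with $|F_n|\le C(\im z)^{-K}$ on a semicircle around $\la_0$. Suppose that the densities of $F_n$ are bounded in $L^1$ and converge weakly to a point mass $r$ at $\la_0$. Then $F-r/(\la_0-z)$ is real holomorphic near $\la_0$.
\end{itemize}
Near any front $\la_0\notin\Si_+$,
\be\label{dens}
\phi_-/W\ \text{ has density }\ w\phi_+,\qquad w=\rho_-/(\pi|W|^2).
\ee
This follows from \eqref{img} and \eqref{split} once the measure of $g_0$ has no atom at $\la_0$. Lemma~\ref{lem:data} and the Poisson formula give $\im m_-(\la_0+\I s)\ge c\sqrt s$. So $|g_0(\la_0+\I s)|\le Cs^{-1/2}$, which excludes an atom.

\begin{proof}[Proof of Theorem~\ref{thm1}]
It suffices to show that the error tends to zero along a subsequence of any admissible sequence $(x_n,t_n)$. We take the subsequence of Theorem~\ref{thm:limit}, so that $q(x_n,t_n)\to\tilde q(0)$.

\emph{Case 1: $|\la_n-\la_0|\le\varepsilon$ with $\la_0\in\mathcal P$.} Both $\E^{\mp\I\beta_n}u_\pm^n$ are real holomorphic near $[\la_0-\varepsilon,\la_0+\varepsilon]$, and they converge there by (F2). The residue of the Green function at $t=0$ gives $\lim_{z\to\la_0}(\la_0-z)\phi_-/W=\ga(\la_0)\phi_+(\la_0)$. This identity persists in time, as both sides solve \eqref{lax}. So the limit solves the soliton model problem, with $\ga$ a limit point of $\ga(\la_0)\E^{-2\re\Phi_n(\la_0)}$. Lemma~\ref{lem:sol} and the continuity of $Q^+_{\la_0}$ give \eqref{as2}.

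\emph{Case 2: $\la_*=-\infty$, or $\la_*\in\R\setminus(S_{\la_*}\cup\mathcal P)$.} For large $n$, the $\la_n$ lie in one component of $\R\setminus(\Si\cup\mathcal P)$. By Lemma~\ref{lem:model} it is enough to show that the limit solves the model problem for this component. For $\la_*=-\infty$ there is nothing to check. For $\la_*\notin\Si$, holomorphy at $\la_*$ follows from (F2).

Otherwise $\la_*$ is a front approached from outside $\Si$, say from the left. Then $\la_*\notin\Si_+$, and $U^n_+$ is real holomorphic and bounded near $\la_*$. By \eqref{dens}, $U_-^n$ has density $wU_+^n\E^{-2\re\Phi_n}$. This tends to zero in $L^1$, by Lemma~\ref{lem:phase} and dominated convergence. So $U_-$ is holomorphic at $\la_*$, by (F3).

\emph{Case 3: $\la_*\in S_{\la_*}$ or $\la_*=+\infty$.} The limit solves the model problem, so $\tilde q(0)=Q_{\la_*}(\beta)$. It remains to show that $Q_{\la_n}(\beta(x_n,t_n))$ has the same limit. No band of $S_{\la_n}$ shrinks to a point, and at most one gap closes.

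Let $G_k$ be a gap which stays open. The polynomial $Y\Omega_k$ has one zero in each other bounded gap, and its leading coefficient stays bounded. If $z_0$ lies in a gap $(E',E'')$, then for real $E$
\[
\frac{|E-z_0|}{|(E-E')(E-E'')|^{1/2}}\le\Big|\frac{E-E'}{E-E''}\Big|^{1/2}+\Big|\frac{E-E''}{E-E'}\Big|^{1/2}.
\]
So the $\Omega_k$ are bounded in $L^{3/2}(\R)$ and uniformly $O(|E|^{-3/2})$ at infinity. They converge a.e.\ to the normalized differentials of $S_{\la_*}$. The functions $\eta$ converge a.e.\ and have a common majorant with logarithmic singularities and logarithmic growth. Hence the $\Delta_k$ converge. A closing gap contributes $o(1)$ to $Q_{\la_n}$ and to the $k$-th equation in \eqref{jac}. So every limit point of the remaining pairs $(\mu_j,\sigma_j)$ solves \eqref{jac} for $\la_*$. By uniqueness, \eqref{as1} follows.
\end{proof}

\section{Asymptotic solitons near a front}\label{sec4}

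We prove Theorem~\ref{thm2} for the upper signs, so that $I=[\la_0,\la]$. For the lower signs, interchange $\phi_+$ and $\phi_-$, replace $\Phi$ by $-\Phi$, and apply the same local argument after the reflection $z\mapsto2\la_0-\ol z$.

Take a sequence as in Theorem~\ref{thm:limit} with $\la_n\downarrow\la_0$, and fix $y$. We mostly omit the index $n$. Note that $\nu/t\to0$. We may assume that $\nu-l\to\vartheta$ and $\ga_l\to\ga\in[0,\infty]$. Let $U^n_\pm$ and $U_\pm$ refer to the gap to the right of $I$. With $\Lambda=\Phi-\Phi(\la)$ we have
\[
U_+^n=\phi_+\E^{\Lambda},\qquad U_-^n=\phi_-\E^{-\Lambda}/W .
\]
Our task is to find the singularity of $U_\pm$ at $\la_0$.

\subsection{The local coordinate}

Let $f_*$ be the function $f$ for $\la=\la_0$, and put $k(z)=(f_*(z)-f_*(\la_0))/a$, so that $k(z)\sim z-\la_0$. Fix a small disc $\mathbb D$ around $\la_0$. By \eqref{fprime}, $\Lambda'/t$ is the product of $\sqrt{(z-\la)/(z-\la_0)}$ and a real holomorphic function which tends to $ak'$ in $\mathbb D$. The function
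\[
\Lambda_\nu(\zeta)=\int_{4\nu}^\zeta\sqrt{\frac14-\frac\nu s}\,ds=\frac\zeta2-\nu\log\zeta+\nu\log\frac\nu\E+o(1),\qquad\zeta\to\infty,
\]
maps $\C^+$ conformally onto the domain above the broken line $(-\infty-\I\pi\nu,-\I\pi\nu]\cup[-\I\pi\nu,0]\cup[0,\infty)$.

The function $\Lambda$ maps the diameter of $\mathbb D$ into this line. It maps the upper semicircle into the closure of the domain, because $\Lambda/t\to ak$ in $C^1$ near the semicircle. By the argument principle, $\Lambda$ maps the upper half-disc into the domain. Hence $\zeta(z)=\Lambda_\nu^{-1}(\Lambda(z))$ extends by reflection to a real holomorphic function in $\mathbb D$ with $\zeta(\la_0)=0$. Since $\Lambda_\nu(\zeta)=t\Lambda_{\nu/t}(\zeta/t)$,
\be\label{zeta}
\frac{\zeta(z)}{2at}\to k(z)\quad\text{uniformly in }\mathbb D .
\ee
After shrinking $\mathbb D$, we may assume that $\zeta$ is conformal and $\im\zeta\ge ct\im z$ in the upper half-disc.

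Let $L_j$ be the monic Laguerre polynomial for the weight $s^\alpha\E^{-s}$. Its squared norm is $h_j=j!\,\Gamma(j+\alpha+1)$, its zeros lie in $(0,C(1+j))$, and the probability measure $h_j^{-1}L_j^2s^\alpha\E^{-s}ds$ has mean $2j+\alpha+1$ (see \cite{Sz}).

Let $j-\nu$ be bounded and $|\zeta|/(1+\nu)$ large. Then $\sigma=L_j'/L_j$ satisfies $\sigma=O(j/\zeta)$ and $\sigma'=O(j/\zeta^2)$. The Laguerre equation $\zeta(\sigma'+\sigma^2)+(\alpha+1-\zeta)\sigma+j=0$ gives $(\frac12-\sigma)^2=\frac14-\frac j\zeta+O(j/\zeta^2)$. Thus
\[
\tfrac12-\sigma=\Lambda_\nu'-\frac{j-\nu}{\zeta}+O\Big(\frac{1+\nu}{\zeta^2}\Big).
\]
Integrating from infinity, we get
\be\label{lag}
L_j(\zeta)\,\E^{-\zeta/2+\Lambda_\nu(\zeta)}=\Big(\frac\nu\E\Big)^\nu\zeta^{j-\nu}\Big(1+O\Big(\frac{1+\nu}{|\zeta|}\Big)\Big).
\ee
Put
\[
\ell_j(z)=\Big(\frac{(2at)^{\alpha+1}}{w_0h_j}\Big)^{1/2}L_j(\zeta)\E^{-\zeta/2},\qquad C_j(z)=\frac{2at}{h_j}\int_0^\infty\frac{L_j(s)^2s^\alpha\E^{-s}}{s-\zeta(z)}ds .
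\]
Since $j=o(t)$, formulas \eqref{gaj}, \eqref{zeta} and \eqref{lag} give, in the upper half-disc,
\be\label{outer}
\ell_j\E^\Lambda=\ga_j^{-1/2}k^{j-\nu}(1+o(1)),\qquad C_j\to-\frac1k,\qquad|C_j|\le\frac C{\im z}.
\ee
The first relation is uniform away from $\la_0$.

\subsection{The pole condition}

Let $w_n=w_0(\zeta/2at)^\alpha$ for $E>\la_0$, and $w_n=0$ otherwise. Consider
\be\label{AB}
\mathcal A_j=\frac{\ell_j\phi_-}W=\ga_j^{-1/2}k^{j-\nu}U_-^n(1+o(1)),\qquad
\mathcal B_j=\frac{C_j\phi_+}{\ell_j}=\ga_j^{1/2}k^{\nu-j}C_jU_+^n(1+o(1)).
\ee
By \eqref{dens}, $\mathcal A_j$ has density $\ell_j\phi_+w$. By orthogonality, one factor $L_j(s)$ in $C_j$ can be replaced by $L_j(\zeta)$. So $\mathcal B_j$ has no poles, and its density is $\ell_j\phi_+w_n$.

On the diameter of $\mathbb D$ we have $\int\phi_+^2w\le C$, by \eqref{img} and \eqref{gint}. The measures $\ell_j^2w_n\,dE$ have bounded mass and concentrate at $\la_0$, since $j=o(t)$. By \eqref{reg} and \eqref{zeta}, the ratio $w_n/w$ is bounded above and below, and it tends to $1$ as $n\to\infty$ and $E\downarrow\la_0$. By the Cauchy--Schwarz inequality, both densities are therefore bounded in $L^1$. Along a subsequence they converge weakly to \emph{the same} point mass $r_j$ at $\la_0$.

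Stirling's formula gives $\ga_j\asymp(t/(1+\nu))^{2\nu-2j-\alpha-1}$. By the choice of $l$, we have $\ga_{l+1}\to0$, and $\ga_{l-1}\to\infty$ if $l\ge1$. Put
\[
\hat U_+=k^{\vartheta}U_+,\qquad\hat U_-=k^{-\vartheta}U_- .
\]
We apply (F3) to multiples of the functions \eqref{AB}. The required bounds on a semicircle follow from Lemma~\ref{lem:apriori} and \eqref{outer}.
\begin{itemize}
\item $\ga_{l+1}^{1/2}\mathcal A_{l+1}\to k\hat U_-$, and the densities tend to zero. So $k\hat U_-$ is real holomorphic at $\la_0$.
\item If $l\ge1$, then $\ga_{l-1}^{-1/2}\mathcal B_{l-1}\to-\hat U_+$, and the densities tend to zero. If $l=0$, the real holomorphic functions $\ga_0^{-1/2}\phi_+/\ell_0$ tend to $\hat U_+$. In both cases $\hat U_+$ is real holomorphic at $\la_0$.
\item If $\ga<\infty$, then $\ga_l^{1/2}\mathcal A_l\to\hat U_-$ gives $\lim_{z\to\la_0}(\la_0-z)\hat U_-=\ga^{1/2}r_l$.
\item If $\ga>0$, then $\ga_l^{-1/2}\mathcal B_l\to-\hat U_+/k$ gives $\hat U_+(\la_0)=\ga^{-1/2}r_l$.
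\end{itemize}
Thus $\hat U_\pm$ satisfy \eqref{pole} with the constant $\ga$, for every $y$.

Finally, consider the functions $B_{\la_0}^{\pm\vartheta}u_\pm$. They satisfy (M1) and (M2), since $|B_{\la_0}|=1$ on $S_{\la_0}$. They satisfy (M3) with the limits of the phases $\hat\beta_j$ from \eqref{gaj}. These phases are well defined modulo $\pi$: across $I$ from left to right, $\im\Phi$ increases by $\pi\nu$ and $\arg B_{\la_0}$ decreases by $\pi$.

Near $\la_0$, the quotient $B_{\la_0}/k$ is a unimodular constant times a real holomorphic function with value $|B_{\la_0}'(\la_0)|$ at $\la_0$. So $B_{\la_0}^{\pm\vartheta}u_\pm$ solve the soliton model problem with the constant $\ga|B'_{\la_0}(\la_0)|^{-2\vartheta}$. Lemma~\ref{lem:sol} and the continuity of $Q^+_{\la_0}$ give \eqref{as3}, and Theorem~\ref{thm2} follows. \qed

\end{document}
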